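\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Cs}{\mathbb{C}_\infty}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Unbounded Siegel Disks]{Finding Singular Values on the Boundaries of Unbounded Siegel Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Siegel disk, singular value, Eremenko--Lyubich class, Lakes of Wada, double pass, Brownian loop measure}
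\subjclass[2020]{Primary: 37F50; Secondary: 30D05, 37F10, 54F15, 60J65}

\begin{abstract}
Let $f$ be a transcendental entire function whose finite singular values form a bounded set. We show that every unbounded cycle $U$ of Siegel disks of $f$ has a finite singular value on its boundary. This answers a question of Herman, Baker and Rippon throughout the Eremenko--Lyubich class. Rempe had answered it when all singular values lie in the Julia set. The proof shows that, if $\partial U$ contains no finite singular value, then $U$ cannot make a \emph{double pass}: it cannot approach one boundary point along two different sheets of $f^{-1}$. Every small curve around such a point would cross both passes, and we count these curves with the Brownian loop measure.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{continuum} we mean a nonempty compact connected subset of the Riemann sphere $\Cs=\C\cup\{\infty\}$. Closures and boundaries are taken in $\Cs$, and distances are spherical unless absolute values are written. Let $W\subset\Cs$ be open, and let $f:W\to\Cs$ be holomorphic and nowhere locally constant. A point $y$ is a \emph{regular value} if it lies in an open disk $\Delta$ such that $f$ maps each component of $f^{-1}(\Delta)$ conformally onto $\Delta$. The remaining points are the \emph{singular values}, and they form a closed set $S(f)$. Over any simply connected domain disjoint from $S(f)$, the map $f$ splits into conformal inverse branches with disjoint images. If $f$ is transcendental entire, then $S(f)$ consists of $\infty$ and the closure of the set of critical and asymptotic values. Such an $f$ belongs to the \emph{Eremenko--Lyubich class} $\cB$ if $S(f)\cap\C$ is bounded.

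A \emph{Siegel disk} is a periodic Fatou component on which the first return map is conjugate to an irrational rotation of the unit disk. For a transcendental function it may be unbounded. Herman \cite{herman} showed that this happens for exponential maps with Diophantine rotation number. He, and also Baker and Rippon, asked the following about these maps (see \cite{rempe04}): \emph{must the boundary of an unbounded Siegel disk contain a finite singular value?} Rempe gave a positive answer for exponential maps \cite{rempe04}, and later for those functions in $\cB$ whose singular values all lie in the Julia set \cite{rempe08}. To our knowledge, the question has remained open for the class $\cB$, and even for functions with finitely many singular values.

The difficulty is topological. The closure of a Siegel disk might separate singular values from one another, as a Lakes of Wada continuum separates its lakes. The disk could then wind among them and return to the same place on many different sheets of $f^{-1}$.

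Curry, Mayer and Tymchatyn \cite{cmt} showed how to recognize wild continua without examining their intrinsic structure. Their double-pass condition records only how complementary domains travel between two disjoint balls, and their proof ends with a closed curve that a connected set is forced to cross. We borrow their term, and our argument has similar features. For us the two balls are two preimages of a single ball, and the closed curves are those which surround its center. One curve does not yield a contradiction here, so we measure the family of all of them.

The following definitions make this precise.

\begin{definition}\label{def:cycle}
A \emph{rotation cycle} of $f$ is a union $U\subset W$ of disjoint domains $U_0,\dots,U_{p-1}$ with two properties. First, $f$ maps each $U_i$ conformally onto $U_{i+1}$, indices being taken modulo $p$. Second, $f^p|U_0$ is conformally conjugate to an irrational rotation of the unit disk or of a round annulus of finite modulus. We write $\varphi:U\to U$ for the inverse of $f|U$.
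\end{definition}

Cycles of Siegel disks and of Herman rings are rotation cycles. Using closed round disks or annuli in the linearizing coordinate, we fix compact sets
\begin{equation}\label{eq:exhaustion}
Z_0\subset Z_1\subset\cdots\subset U,\qquad \bigcup_k Z_k=U,\qquad f(Z_k)=Z_k,
\end{equation}
such that $Z_0$ has interior points in every component of $U$.

\begin{definition}\label{def:pass}
Let $y\in\partial U\setminus S(f)$, and let $\Delta$ be an open disk about $y$ which misses $S(f)$. The \emph{passes} of $U$ through $\Delta$ are the sets
\[
P_g=\{w\in U\cap\Delta \mid \varphi(w)=g(w)\}=f\bigl(U\cap g(\Delta)\bigr),
\]
where $g$ ranges over the inverse branches of $f$ on $\Delta$. We say that $U$ makes a \emph{double pass} at $y$ if every neighborhood of $y$ meets at least two passes.
\end{definition}

The passes are disjoint open sets whose union is $U\cap\Delta$. Thus every connected subset of $U\cap\Delta$ lies in one pass. Whether $U$ makes a double pass at $y$ does not depend on $\Delta$.

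Our main result is proved in Section~\ref{sec:main}. It makes no assumption on the rotation number, the period, the order of growth, or the orbits of the singular values.

\begin{theorem}[Boundedness Theorem]\label{main}
Let $f\in\cB$, and let $U$ be a cycle of Siegel disks of $f$. If $\partial U$ contains no finite singular value of $f$, then $U$ is bounded and $f$ is injective on a neighborhood of $\overline U$.
\end{theorem}

We prove a corresponding statement for arbitrary holomorphic maps, and hence for meromorphic functions, in Theorem~\ref{general}. In Section~\ref{sec:further} we deduce that, in the class $\cB$, a finite singular value also lies on $\partial U$ if the rotation number is Diophantine, or if one of the disks is a Lake of Wada.

\section{Partial and Prior Results}

\subsection{Brief History}

Let $\cH$ be the set of irrational numbers $\alpha$ such that every orientation-preserving analytic circle diffeomorphism with rotation number $\alpha$ is analytically conjugate to a rotation. It contains all Diophantine numbers \cite{yoccoz}. Extending work of Ghys, Herman obtained the following; we quote the form given in \cite{cr}.

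\begin{theorem}[Herman, \cite{herman}]
A rational map of degree at least two is not injective on any neighborhood of the boundary of a fixed Siegel disk with rotation number in $\cH$.
\end{theorem}

Injectivity on the boundary is therefore a central issue. Rogers identified the continuum which stands in the way for polynomials.

\begin{theorem}[Rogers, \cite{rogers}; see \cite{cr}]
Suppose that a polynomial has a fixed Siegel disk with rotation number in $\cH$. Then the boundary of the disk contains a critical point, or it is an indecomposable continuum which is the common boundary of at least three domains.
\end{theorem}

Critical points have been found on the boundaries of bounded Siegel disks for rotation numbers of bounded type \cite{gs}, and for certain maps with two singular values \cite{cr,bf}. Pseudo-Siegel bounds \cite{dl,dlz} give much finer information for polynomials. None of these results concerns unbounded disks. For those, the closest earlier work is the following.

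\begin{theorem}[Rempe, \cite{rempe08}]\label{rempe}
Let $U$ be a fixed Siegel disk of $f\in\cB$.
\begin{enumerate}
\item If $f$ restricts to a homeomorphism of $\partial U\cap\C$, then $U$ is bounded.
\item If all finite singular values of $f$ lie in the Julia set and none lies on $\partial U$, then the hypothesis of \textup{(1)} holds.
\end{enumerate}
\end{theorem}

Theorem~\ref{main} removes the assumption about the Julia set. Its last step, Lemma~\ref{bounded}, is a version of part (1), which we prove for cycles. The new step is Lemma~\ref{count}. It compares a conformally invariant quantity with its pullback and bounds the loss caused by singular values. In this respect it resembles Ye's hyperbolic area method \cite{ye,dpu,lim}, although the quantity is a different one.

We will use two standard facts about entire functions.

\begin{theorem}[Eremenko and Lyubich, {\cite[Section 2]{el}}]\label{EL}
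Let $f\in\cB$. For all large $r$, the set $V=\{z\in\C\mid |f(z)|>r\}$ has the following properties.
\begin{enumerate}
\item Its components are simply connected and do not contain $0$.
\item The map $f:V\to\{w\in\C\mid |w|>r\}$ is a covering.
\item $|zf'(z)|\ge 2|f(z)|$ for all $z\in V$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Rippon and Stallard, {\cite[Theorem 1.1]{rs}}]\label{RS}
Let $f$ be transcendental entire. For all large $R$ there is a nonempty set $A_R\subset\{z\in\C\mid |z|\ge R\}$, closed in $\C$, such that $f(A_R)\subset A_R$ and every component of $A_R$ is unbounded.
\end{theorem}

Here $A_R$ is the set of points with $|f^n(z)|\ge M^n(R)$ for all $n\ge0$, where $M$ is the maximum modulus function of $f$.

\subsection{Measuring Families of Continua}

For an open set $O$, let $\cC(O)$ be the space of continua contained in $O$, with the Hausdorff metric. It is an open subset of the separable space $\cC(\Cs)$. For $y\in\C$ and $r>0$, let $\cR(y,r)$ be the family of continua in the annulus $\{r<|z-y|<2r\}$ which separate its two boundary circles. This family is relatively closed among the continua in the annulus, so it is Borel.

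The next lemma contains all the probability that we need. The measure is the Brownian loop measure of Lawler and Werner \cite{lw}.

\begin{lemma}\label{loops}
There is a Borel measure $\mu$ on $\cC(\Cs)$ with the following properties.
\begin{enumerate}
\item If $g:O\to O'$ is a conformal isomorphism between domains in $\Cs$, then $\mu(g(\cF))=\mu(\cF)$ for every Borel family $\cF\subset\cC(O)$.
\item If $Z$ is a set with nonempty interior and $\delta>0$, then the continua which miss $Z$ and have diameter at least $\delta$ are contained in a family of finite measure.
\item The number $\kappa=\mu(\cR(y,r))$ is positive and independent of $y$ and $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf P_{z,t}$ be the law of the trace of a planar Brownian bridge of duration $t$ from $z$ to $z$. With $dA$ denoting Euclidean area, put
\[
\mu=\int_{\C}\int_0^\infty \mathbf P_{z,t}\,\frac{dt}{2\pi t^2}\,dA(z).
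\]
For domains in $\C$, property (1) is proved in \cite[Section 4.1]{lw}. The continua through any given point form a $\mu$-null family. Hence we may delete $\infty$ and $g^{-1}(\infty)$ from $O$, and (1) holds in the sphere.

For (2), rotate the sphere so that $Z$ is a neighborhood of $\infty$. The continua in question then lie in a bounded disk, and their Euclidean diameters are at least some $\eta>0$. A bridge of duration $t$ has diameter at least $\eta$ with probability at most $Ce^{-c\eta^2/t}$, where $C,c>0$ are absolute constants. Since $\int_0^\infty e^{-c\eta^2/t}t^{-2}\,dt<\infty$ and the disk has finite area, (2) follows.

For (3), independence of $y$ and $r$ follows from (1). Through each point $z$ of the annulus there is a closed curve in the annulus which winds once around $y$. With positive probability, a bridge based at $z$ stays uniformly close to this curve, and then its trace belongs to $\cR(y,r)$. Thus $\kappa>0$.
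\end{proof}

\section{The Boundedness Theorem}\label{sec:main}

We begin with two examples. The first shows that the conclusion of Theorem~\ref{main} can fail when there is a singular value on the boundary. The second shows that the theorem is not a consequence of covering theory alone.

\subsection{Examples}

\begin{example}
Let $f(z)=e^{2\pi i\alpha}(e^z-1)$ with $\alpha$ Diophantine. The Siegel disk about $0$ is unbounded \cite{herman}, and its boundary contains the asymptotic value $-e^{2\pi i\alpha}$ \cite{rempe04}. Since $f$ has no critical points, singular values cannot be replaced by critical values in Theorem~\ref{main}.
\end{example}

\begin{example}\label{spiral}
The exponential map is injective on the unbounded domain
\[
D=\Bigl\{x+iy \Bigm| y>1,\ \frac1{y+\pi}<x<\frac1y\Bigr\}.
\]
Its image is a bounded strip which spirals onto the unit circle, and the closure of this strip contains no singular value. The strip approaches each point of the circle along infinitely many branches of the logarithm. To exclude such behavior for a rotation cycle, we must use the invariant compact sets in \eqref{eq:exhaustion}.
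\end{example}

\subsection{Proof of the Boundedness Theorem}

Let $U$ be a rotation cycle of a holomorphic map $f:W\to\Cs$. We call a continuum \emph{good} if it lies in a simply connected domain $O$ disjoint from $S(f)$. The good continua form an open family $\cG$. If $\gamma\subset O$ is good, then the components of $f^{-1}(\gamma)$ are the continua $g(\gamma)$, where $g$ ranges over the inverse branches of $f$ on $O$. We call them the \emph{lifts} of $\gamma$, and we let $n(\gamma)$ be the number of lifts which meet $U$.

\begin{lemma}\label{count}
Let $L\subset\Cs$ be a closed set with $Z_0\subset L$ and $f(L\cap W)\subset L$. Let $\cA$ be the family of continua which meet both $U$ and $\partial U$ and miss $L$. Then $n\ge1$ on $\cA\cap\cG$, and
\[
\int_{\cA\cap\cG}\bigl(n(\gamma)-1\bigr)\,d\mu(\gamma)\le\mu(\cA\setminus\cG).
\]
\end{lemma}

\begin{proof}
Fix $k$, and let $\cA_k$ be the Borel family of members of $\cA$ which meet $Z_k$. Each of them misses $Z_0$ and has diameter at least the distance from $Z_k$ to $\partial U$. By Lemma~\ref{loops}(2),
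\begin{equation}\label{eq:finite}
\mu(\cA_k)<\infty.
\end{equation}
For $\gamma\in\cG$, let $n_k(\gamma)$ be the number of lifts of $\gamma$ which meet $Z_k$. We make two observations about a continuum $\gamma\in\cA_k\cap\cG$.

First, $n_k(\gamma)\ge1$. Indeed, if $w\in\gamma\cap Z_k$, then $\varphi(w)\in Z_k$, and $\varphi(w)$ lies on a lift of $\gamma$.

Second, every lift $\gamma'$ of $\gamma$ which meets $Z_k$ belongs to $\cA_k$. It misses $L$, because $f(L\cap W)\subset L$ and $\gamma$ misses $L$. It is not contained in $U$, because $f(U)=U$ and $\gamma=f(\gamma')$ meets $\partial U$. Being connected, $\gamma'$ meets $\partial U$.

By the Lindel\"of property, $\cG$ is covered by countably many families $\cC(O_i)$, where each $O_i$ is a simply connected domain disjoint from $S(f)$. Partition $\cA_k\cap\cG$ into Borel families $\cF_i\subset\cC(O_i)$. Let $g_{i,j}$ be the inverse branches of $f$ on $O_i$, and put
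\[
\cF_{i,j}=\{\gamma\in\cF_i\mid g_{i,j}(\gamma)\cap Z_k\ne\emptyset\}.
\]
By the second observation, the Borel families $g_{i,j}(\cF_{i,j})$ are contained in $\cA_k$. They are pairwise disjoint: a lift determines its image under $f$, hence the index $i$, and different branches on $O_i$ have disjoint images. By Lemma~\ref{loops}(1),
\[
\mu(\cA_k)\ge\sum_{i,j}\mu\bigl(g_{i,j}(\cF_{i,j})\bigr)
=\sum_{i,j}\mu(\cF_{i,j})
=\int_{\cA_k\cap\cG}n_k\,d\mu .
\]
In view of \eqref{eq:finite}, we may subtract $\mu(\cA_k\cap\cG)$ from both sides. This gives
\[
\int_{\cA_k\cap\cG}(n_k-1)\,d\mu\le\mu(\cA_k\setminus\cG)\le\mu(\cA\setminus\cG).
\]
By the first observation the integrand is nonnegative. As $k\to\infty$, the families $\cA_k$ increase to $\cA$ and the functions $n_k$ increase to $n$. The lemma follows by monotone convergence.
\end{proof}

We next choose $L$ so that the right-hand side is finite. For an entire function this takes some care, since $\infty$ is a singular value and the curves which wind around it have infinite measure. We discard those curves by putting an unbounded invariant set into $L$.

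\begin{lemma}\label{cutoff}
Assume that one of the following holds.
\begin{enumerate}
\item[(a)] $\partial U\cap S(f)=\emptyset$.
\item[(b)] $f\in\cB$ and $\partial U\cap S(f)\subset\{\infty\}$.
\end{enumerate}
Then, for each $y\in\partial U\setminus S(f)$, the set $L$ in Lemma~\ref{count} can be chosen so that $y\notin L$ and $\mu(\cA\setminus\cG)<\infty$.
\end{lemma}

\begin{proof}
In each case we find $L$ and a compact set $D$ such that
\begin{equation}\label{eq:D}
D\cap\partial U\cap S(f)=\emptyset,\quad\text{and every member of $\cA$ which misses $D$ is good.}
\end{equation}
In case (a), take $L=Z_0$ and $D=\Cs$.

In case (b), the point $y$ is finite. Choose $R>|y|$ as in Theorem~\ref{RS}, and put $L=Z_0\cup A_R\cup\{\infty\}$. This set is closed, it misses $y$, and $f(L\cap\C)\subset L$. Let $A$ be a component of $A_R$. Let $D\subset\C$ be a closed disk which meets $A$ and contains all finite singular values. Then $T=D\cup A\cup\{\infty\}$ is a continuum containing $S(f)$. A member of $\cA$ which misses $D$ lies in a component of $\Cs\setminus T$. Such a component is simply connected, so \eqref{eq:D} holds.

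In both cases the compact sets $D$, $\partial U$ and $S(f)$ have no common point. Hence there is $\delta>0$ such that no disk of radius $\delta$ meets all three. Suppose that $\gamma\in\cA$ meets $D$ and has diameter less than $\delta$. The open disk of radius $\delta$ about a point of $\gamma$ contains $\gamma$, so it meets $D$ and $\partial U$. It therefore misses $S(f)$, and $\gamma$ is good.

Thus every member of $\cA\setminus\cG$ has diameter at least $\delta$. Since these continua also miss $Z_0$, Lemma~\ref{loops}(2) completes the proof.
\end{proof}

\begin{lemma}\label{single}
Under either hypothesis of Lemma~\ref{cutoff}, $U$ makes no double pass at any point of $\partial U\setminus S(f)$. Consequently, $\varphi$ extends to a continuous map from $U\cup(\partial U\setminus S(f))$ into $W$.
\end{lemma}

\begin{proof}
Suppose that $U$ makes a double pass at $y\in\partial U\setminus S(f)$. In case (b), $y\ne\infty$; in case (a), we arrange this by a M\"obius conjugation. Take $L$ from Lemma~\ref{cutoff}, and choose a disk $\Delta=\{|z-y|<r\}$ which misses $L\cup S(f)$.

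Fix $j\ge2$ and $\gamma\in\cR(y,2^{-j}r)$. Two different passes $P_g$ and $P_h$ through $\Delta$ meet the disk $\{|z-y|<2^{-j}r\}$. Join a point of $P_g$ in this disk to $Z_0$ by a path in $U$. Since $Z_0$ misses $\Delta$, the path reaches the circle $\{|z-y|=2^{1-j}r\}$. Until it first does so, it stays in $U\cap\Delta$, and hence in $P_g$. This part of the path crosses the annulus whose boundary circles are separated by $\gamma$. Therefore $\gamma$ meets $P_g$. In the same way, $\gamma$ meets $P_h$.

A connected subset of $U\cap\Delta$ lies in a single pass. So $\gamma$ is not contained in $U$, and it meets $\partial U$. As $\gamma\subset\Delta$, we have $\gamma\in\cA\cap\cG$. The distinct lifts $g(\gamma)$ and $h(\gamma)$ both meet $U$, so $n(\gamma)\ge2$.

The families $\cR(y,2^{-j}r)$, $j\ge2$, are pairwise disjoint, and each has measure $\kappa>0$. Hence the integral in Lemma~\ref{count} is infinite. This contradicts Lemma~\ref{cutoff}.

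It follows that each $y\in\partial U\setminus S(f)$ lies in an open disk $B$ on which there is an inverse branch $g:B\to W$ with $\varphi=g$ on $U\cap B$. These branches provide the continuous extension.
\end{proof}

This already settles the problem when $\infty$ plays no special role.

\begin{theorem}\label{general}
Let $U$ be a rotation cycle of a holomorphic map $f:W\to\Cs$, and suppose that $\partial U\cap S(f)=\emptyset$. Then $\overline U\subset W$, and $f$ is injective on a neighborhood of $\overline U$.
\end{theorem}

\begin{proof}
By Lemma~\ref{single}, $\varphi$ extends to a continuous map $\overline U\to W$. Since $\varphi(U)=U$, its image is $\overline U$. Hence $\overline U\subset W$. By continuity $f\circ\varphi$ is the identity on $\overline U$, so $f$ is a bijection of $\overline U$, and it maps $\partial U$ onto $\partial U$. There is no critical point in $U$. There is none on $\partial U$ either, since $\partial U$ contains no critical value. A map which is injective on a compact set, and locally injective at each of its points, is injective on a neighborhood of that set.
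\end{proof}

In particular, an unbounded cycle of Siegel disks or Herman rings of a meromorphic function on $\C$ always has a singular value on its boundary in $\Cs$. For an entire function this says nothing, because that value could be $\infty$. The following version of Theorem~\ref{rempe}(1) closes the gap.

\begin{lemma}\label{bounded}
Let $U$ be a cycle of Siegel disks of $f\in\cB$. If $\varphi$ maps bounded subsets of $U$ to bounded sets, then $U$ is bounded.
\end{lemma}

\begin{proof}
Suppose that $U$ is unbounded. Take $r$ and $V$ from Theorem~\ref{EL}, and fix a holomorphic branch $\lambda$ of the logarithm on $V$. Choose $\rho>r+1$ so large that every component of $U$ meets $\{|z|<\rho\}$, and that $|\varphi(w)|<\rho$ for all $w\in U$ with $|w|\le r+1$. The latter condition gives
\begin{equation}\label{eq:tract}
|f(z)|>r+1\qquad\text{whenever } z\in U \text{ and } |z|\ge\rho .
\end{equation}
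Next choose $\rho'\ge\rho$ so that $|\varphi(w)|\le\rho'$ for all $w\in U$ with $|w|\le\rho$. The set
\[
Q=\{z\in\C\mid |z|\le\rho',\ |f(z)|\ge r+1\}
\]
is a compact subset of $V$. Let $C$ be an upper bound for $|\lambda|$ on $Q$.

For large $k$, the compact set $Z_k\cap\{|z|\ge\rho\}$ is nonempty, and by \eqref{eq:tract} it lies in $V$. Let $m$ be the maximum of $|\lambda|$ on this set, attained at $z$, and put $w=f(z)\in Z_k$. We claim that $m\le3C$.

If $|w|\le\rho$, then $z=\varphi(w)\in Q$, so $m\le C$. Assume that $|w|>\rho$; then $|\lambda(w)|\le m$. Choose a path $\sigma$ in $U\cap\{|\zeta|\ge\rho\}$ from a point $w_0$ with $|w_0|=\rho$ to $w$. Both $w_0$ and $\varphi(w_0)$ belong to $Q$. By \eqref{eq:tract}, $\sigma$ lies in $V$, so $\lambda\circ\sigma$ is a path in the half-plane $H=\{\operatorname{Re}\zeta>\log r\}$.

By Theorem~\ref{EL}(2), there is a holomorphic map $\psi:H\to V$ with $f\circ\psi=\exp$ and $\psi(\lambda(w_0))=\varphi(w_0)$. The paths $\psi\circ\lambda\circ\sigma$ and $\varphi\circ\sigma$ are lifts of $\sigma$ with the same initial point. Hence $\psi(\lambda(w))=z$. By Theorem~\ref{EL}(3),
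\[
|(\lambda\circ\psi)'|=\left|\frac{f\circ\psi}{\psi\cdot(f'\circ\psi)}\right|\le\frac12\qquad\text{on } H.
\]
Since $H$ is convex, we obtain
\[
m=|\lambda(z)|\le|\lambda(\varphi(w_0))|+\tfrac12|\lambda(w)-\lambda(w_0)|\le C+\tfrac12(m+C).
\]
This proves the claim.

Thus every $\zeta\in Z_k$ satisfies $|\zeta|\le\max(\rho,e^{3C})$. This bound does not depend on $k$, which contradicts the assumption that $U$ is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Hypothesis (b) of Lemma~\ref{cutoff} holds. By Lemma~\ref{single}, $\varphi$ extends to a continuous map $\overline U\cap\C\to\C$. Hence it maps bounded subsets of $U$ to bounded sets, and $U$ is bounded by Lemma~\ref{bounded}. Now $\infty\notin\partial U$, so $\partial U\cap S(f)=\emptyset$. Theorem~\ref{general} gives the injectivity.
\end{proof}

\section{Questions and Further Results}\label{sec:further}

We finish with two consequences of Theorem~\ref{main} and two questions. In neither consequence is the disk assumed to be bounded.

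\begin{theorem}\label{consequences}
Let $U$ be a cycle of Siegel disks of $f\in\cB$, and let $U_0$ be one of its components. Then $\partial U$ contains a finite singular value in each of the following cases.
\begin{enumerate}
\item $\Cs\setminus\partial U_0$ has more than two components.
\item The rotation number $\alpha$ of the cycle belongs to $\cH$.
\end{enumerate}
\end{theorem}

The proof of (1) uses linked pairs of points on a circle, as in the proof of the Characterization Theorem of \cite{cmt}. It also uses the theorem of Drach, Pardo-Sim\'on and U\v{c}akar \cite{dpu}, found independently by Prochorov, Rempe and Waterman, that a transcendental entire function has no wandering domain with bounded orbit. The proof of (2) is the external map argument of Ghys and Herman \cite{herman,cr}, which Theorem~\ref{main} makes available.

\begin{proof}
Assume that $\partial U$ contains no finite singular value. Let $p$ be the period, and put $F=f^p$. By Theorem~\ref{main}, $U_0$ is bounded and $F$ is injective on a neighborhood of $\overline{U_0}$. Let $Y_k=Z_k\cap U_0$; this is a closed analytic Jordan disk on which $F$ is conjugate to a rotation. Let $K$ be the union of $\overline{U_0}$ and its bounded complementary domains, and let $\psi:\{|z|>1\}\to\C\setminus K$ be the Riemann map with positive derivative at $\infty$.

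For $s>1$ close to $1$, the map $F$ is injective on the Jordan curve $\psi(\{|z|=s\})$. By the argument principle, it is injective on the closure of the domain $D$ inside this curve. Hence $F|\overline D$ extends to a homeomorphism $G$ of $\Cs$ which fixes $\infty$. Since $G$ preserves $\overline{U_0}$, it permutes the components of $\Cs\setminus\overline{U_0}$ and fixes the unbounded one, $\Omega'$. In particular, $F(K)=K$.

We first show that (1) fails. Suppose that $\Omega$ is a bounded component of $\Cs\setminus\overline{U_0}$. Its boundary lies in the Julia set and the iterates of $F$ are bounded on it. So $\Omega$ is a Fatou component with bounded orbit, and by \cite{dpu} it does not wander. As $G$ acts by a permutation, $G^q(\Omega)=\Omega$ for some $q\ge1$.

Choose $N$ so that the points $0,q\alpha,\dots,Nq\alpha$ cut $\mathbb R/\mathbb Z$ into intervals of length less than $1/2$. Choose $a\in\partial\Omega$ accessible from $\Omega$, and $a'\in\partial\Omega'$ accessible from $\Omega'$, so that the sets
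\[
E=\{G^{qj}(a)\mid 0\le j\le N\}\quad\text{and}\quad E'=\{G^{qj}(a')\mid 0\le j\le N\}
\]
are disjoint. This excludes only finitely many choices of $a'$. The points of $E$ are accessible from $\Omega$, so there is an arcwise connected continuum $X$ with $E\subset X\subset\Omega\cup E$. Choose $X'\subset\Omega'\cup E'$ in the same way. Then $X$, $X'$ and $U_0$ are pairwise disjoint.

Let $\tau$ and $\tau'$ be straight segments from $a$ and $a'$ to nearest points of $Y_k$. Attach the arcs $G^{qj}(\tau)$ to $X$ and the arcs $G^{qj}(\tau')$ to $X'$, for $0\le j\le N$. These arcs shrink to points as $k\to\infty$, so the enlarged continua are still disjoint for large $k$. Each of them meets $Y_k$ exactly in $N+1$ consecutive points of an orbit of $F^q$ on $\partial Y_k$.

By the choice of $N$, these two finite sets cannot lie in disjoint arcs of $\partial Y_k$. So a pair of points in one is linked with a pair in the other. The two pairs are joined by disjoint arcs in the closed exterior of $Y_k$, which contradicts the Jordan curve theorem. Therefore $U_0$ and $\Omega'$ are the only components of $\Cs\setminus\partial U_0$.

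We now show that (2) fails. Fix $r\in(1,s)$, and let $\psi_k:\{|z|>1\}\to\C\setminus Y_k$ be the Riemann maps normalized like $\psi$. By the Carath\'eodory kernel theorem, $\psi_k\to\psi$ and $\psi_k^{-1}\to\psi^{-1}$ locally uniformly. For large $k$, the maps
\[
h_k=\psi_k^{-1}\circ F\circ\psi_k\qquad\text{and}\qquad h=\psi^{-1}\circ F\circ\psi
\]
are defined and injective on $\{1<|z|\le r\}$. By reflection they extend to $\{1/r\le|z|\le r\}$, and they restrict to orientation-preserving analytic diffeomorphisms of the unit circle. We have $h_k\to h$ uniformly on $\{|z|=r\}$, by symmetry on $\{|z|=1/r\}$, and hence on the unit circle. There each $h_k$ is conjugate to $F|\partial Y_k$. By continuity of the rotation number, $h$ has rotation number $\alpha$.

If $\alpha\in\cH$, then $h$ is conjugate to a rotation on a neighborhood of the circle. It therefore has an invariant Jordan curve in $\{1<|z|<r\}$ which surrounds the circle. The image of this curve under $\psi$ is invariant under $F$ and surrounds $K$. By the maximum principle, the iterates of $F$ are bounded on a neighborhood of $K$. This is impossible, because $\partial U_0$ lies in the Julia set.
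\end{proof}

Our proof uses the class $\cB$ twice: to bound the measure of the curves which fail to lift, and to obtain expansion near $\infty$. It does not address the following.

\begin{question}
For which entire functions outside $\cB$ must an unbounded cycle of Siegel disks have a finite singular value on its boundary?
\end{question}

Nor does it tell us which kind of singular value occurs. Once any finite singular value lies on $\partial U$, the small curves surrounding it can make the right-hand side in Lemma~\ref{count} infinite.

\begin{question}
Suppose that an entire function with finitely many singular values has an unbounded cycle of Siegel disks. Must the boundary of the cycle contain a finite asymptotic value?
\end{question}

\end{document}
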